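# THE ISING MODEL ON FINITE GRAPHS AND ISOPERIMETRIC INEQUALITIES

Claude

*Autonomous unpublished manuscript*

Consider the Ising model, or equivalently random-cluster percolation with $q=2$, on a vertex-transitive graph. We bound the growth of its susceptibility from below in terms of the isoperimetric profile, and draw four conclusions. On finite transitive graphs of bounded degree and diameter $o(n/\log n)$, a giant cluster appears exactly at the critical temperature of the local limit. Schramm's locality conjecture holds for the Ising model, with a polynomial rate. On every nonamenable unimodular transitive graph the two-point function is bounded on $\ell^2$ at and somewhat beyond the critical point, so the bubble condition holds. On every transitive expander of bounded degree the transition occurs in a window of width $n^{-1/2}$, in which the magnetization has order $n^{3/4}$, as on the complete graph.

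**1. Introduction.** Alon, Benjamini and Stacey [6] proposed the study of percolation on general finite graphs, and asked for a theory in which its behaviour can be read off from the isoperimetric profile. Their theorems and conjectures suggest a definite picture for transitive graphs of bounded degree on $n$ vertices. Only the nearly one-dimensional graphs, of diameter about $n/\log n$ or more, should be exceptional. For the others the threshold for a giant should depend only on the local structure, and expanders should imitate the complete graph.

For independent percolation much of this has been confirmed. See [20, 15, 14] for the existence, uniqueness and threshold of the giant, and [26] for the critical window on expanders of logarithmic girth. On infinite graphs, Schramm's locality conjecture [7] was proved in [16], supercritical sharpness in [10], and the nonuniqueness conjecture of Benjamini and Schramm [8] in [28]. These proofs depend heavily on independence, and much less is known for dependent models.

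Here we treat the Ising model. Its random-cluster representation weights Bernoulli percolation with $p=1-e^{-2\beta}$ by two to the number of components. The spin correlation $\tau(x,y)$ is then the probability that $x$ and $y$ are connected, and the susceptibility $\chi$ is the expected size of the cluster of a vertex. For this model the link with isoperimetry turns out to be direct. We shall see that on every transitive graph

$$\frac{d}{d\beta}\log\chi\ \ge\ \sum_{xy\in E}|\tau(o,x)-\tau(o,y)|,\tag{1}$$

and the right side is an integral of the edge boundaries of the level sets of $\tau(o,\cdot)$.

Our first results, in Section 3, concern the position of the transition. On all infinite transitive graphs of superlinear growth, $\chi\le C(\beta_c-\beta)^{-3}$ with one absolute constant $C$. It follows that two such graphs of degree $d$ with the same ball of radius $r$ have critical points within $O((d/r)^{1/3})$ of each other. If finite transitive graphs of diameter $o(n/\log n)$ converge locally to $G$, then $\chi$ is bounded for $\beta<\beta_c(G)$ and of order $n$ for $\beta>\beta_c(G)$. Locality was previously known for special families, such as slabs and quotients of $\mathbb Z^d$ [9, 13] and locally tree-like graphs [25].

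In Section 4 we prove that $\chi\asymp(\beta_c-\beta)^{-1}$ on every nonamenable transitive graph. In the unimodular case, which includes all Cayley graphs, $\tau$ is a bounded operator on $\ell^2$ for some $\beta>\beta_c$. This is the Ising counterpart of the theorem of [28]. Mean-field behaviour was obtained by Schonmann [29] for highly nonamenable graphs, and continuity of the transition by Hutchcroft [19] for all nonamenable groups.

In Section 5 we locate the critical window of an arbitrary transitive expander, with no assumption on its girth. Comparable estimates are known for high-dimensional tori [24].

The correlation inequality behind (1) is due to Lebowitz [21]. Lebowitz and Pfister [22] summed it along paths to bound the surface tension; we have not seen it applied to the susceptibility. We combine it with an inequality of Aizenman and Graham [5]. In Section 4, the idea of penalizing paths for containing random walk corridors comes from [28], and the passage from a small norm to boundedness beyond $\beta_c$ comes from [18]. No result of [28] is used.

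1.1. *Expanders and other definitions.* The graph $G=(V,E)$ is simple, connected, transitive and of finite degree $d$, with a fixed vertex $o$. Write $n=|V|$, and read $1/n$ as $0$ if $G$ is infinite. The ball of radius $r$ about $o$ is $\Lambda_r$, and $\partial A$ is the set of edges with exactly one endpoint in $A$. The Cheeger constant $c(G)$ is the infimum of $|\partial A|/|A|$ over finite nonempty sets with $|A|\le n/2$. A finite graph with $c(G)\ge b$ is a *$b$-expander*, and an infinite one with $c(G)>0$ is *nonamenable*. The growth is *superlinear* if $|\Lambda_r|/r$ is unbounded.

We use the following case of the isoperimetric inequality of Tessera and Tointon [30]. There is an absolute constant $c_0>0$ such that, in any transitive graph,

$$|\partial A|\ge c_0\min\{|A|^{1/2},\ |\Lambda_r|/r\}\quad\text{if }1\le r\le\operatorname{diam}G\text{ and }|A|\le|\Lambda_r|/2.\tag{2}$$

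A *kernel* is a nonnegative matrix on $V$ that is invariant under automorphisms. Inequalities between kernels are entrywise, and products are matrix products. The graph is *unimodular* if the row and column sums of every kernel agree. Finite transitive graphs are unimodular.

The Ising model on a finite graph gives $\sigma\in\{\pm1\}^V$ a weight proportional to $\exp(\beta\sum_{xy\in E}\sigma_x\sigma_y)$. On an infinite graph we take the limit with free boundary conditions. Put

$$\tau(x,y)=\langle\sigma_x\sigma_y\rangle,\qquad\chi=\sum_y\tau(o,y),\qquad B=\sum_y\tau(o,y)^2.$$

The sum $B$ is called the *bubble*. On a finite graph the magnetization $M=\sum_x\sigma_x$ has $\langle M^2\rangle=n\chi$.

For a set $F$ of edges, $\tau_F$ refers to the model with the other edges deleted. For a set $U$ of vertices, $\tau_U$ refers to the induced subgraph and is zero if either argument lies outside $U$. Let $\chi_U(v)=\sum_z\tau_U(v,z)$. By Griffiths' inequality, correlations increase with $\beta$ and with the graph. For infinite $G$ let $\beta_c=\sup\{\beta:\chi<\infty\}$. This is also the threshold for spontaneous magnetization [2, 12].

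**2. Two differential inequalities.** We begin by recalling random currents on a finite graph, allowing parallel edges and arbitrary couplings $K_e\ge0$.

A *current* $\mathbf n:E\to\{0,1,\dots\}$ has weight $w(\mathbf n)=\prod_eK_e^{\mathbf n_e}/\mathbf n_e!$. Its *sources* $\partial\mathbf n$ are the vertices at which the total current is odd. Write $xy$ for $\{x\}\triangle\{y\}$. If $Z^A$ is the total weight of currents with sources $A$, then $\tau(x,y)=Z^{xy}/Z^\varnothing$.

We use the switching lemma in the form given in [3]. If $\mathbf n$ ranges over currents on $E$ and $\mathbf n'$ over currents on $F\subseteq E$, then for any $\Phi\ge0$,

$$\sum_{\partial\mathbf n=A,\ \partial\mathbf n'=xy}\Phi(\mathbf n+\mathbf n')w(\mathbf n)w(\mathbf n')=\sum_{\partial\mathbf n=A\triangle xy,\ \partial\mathbf n'=\varnothing}\Phi(\mathbf n+\mathbf n')w(\mathbf n)w(\mathbf n')\mathbf 1[x\overset F\longleftrightarrow y].$$

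The connection must use edges of $F$ on which $\mathbf n+\mathbf n'>0$.

Let $\mathbb P^{A,A'}$ be the law of two independent currents on $E$ with sources $A$ and $A'$, and let $S(x)$ be the cluster of $x$ in their sum. Switching gives

$$\tau(o,x)\,\mathbb P^{ox,\varnothing}(u\in S(o))=\tau(o,u)\tau(u,x).\tag{3}$$

Let $U_4(o,a,b,z)$ be the fourth joint cumulant of the spins at these vertices. It is symmetric in its arguments. Aizenman [1] proved that

$$U_4=-2\tau(o,a)\tau(b,z)\,\mathbb P^{oa,bz}(b\in S(o)),\qquad|U_4|\le2\sum_u\tau(o,u)\tau(a,u)\tau(b,u)\tau(z,u).\tag{4}$$

Define

$$N(o,a;b,z)=\tau(o,a)\tau(b,z)\,\mathbb P^{oa,bz}(b\notin S(o))=\tau(o,a)\tau(b,z)-\tfrac12|U_4|.$$

Given a cluster, the currents outside it are independent currents on the remaining graph. Conditioning on $S(o)$ or on $S(b)$ therefore gives

$$N(o,a;b,z)=\tau(o,a)\,\mathbb E^{oa,\varnothing}\big[\tau_{V\setminus S(o)}(b,z)\big]=\tau(b,z)\,\mathbb E^{\varnothing,bz}\big[\tau_{V\setminus S(b)}(o,a)\big].\tag{5}$$

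The next lemma is a form of the Simon–Lieb inequality [23, 12].

LEMMA 2.1. *For $F\subseteq E$,*

$$\tau(x,z)\le\tau_F(x,z)+\sum_{(u,v)}\tau_F(x,u)K_{uv}\,\tau(v,z),$$

*where the sum is over both orientations of the edges of $E\setminus F$.*

PROOF. By switching, $Z^{xz}Z_F^\varnothing-Z^\varnothing Z_F^{xz}$ is the weight of the pairs with $\partial\mathbf n=xz$ and $\partial\mathbf n'=\varnothing$ in which the $F$-cluster of $x$ misses $z$. This cluster contains exactly one source of $\mathbf n$. So some edge $(u,v)$ leaving it has $\mathbf n_{uv}$ odd, and that edge is not in $F$.

Lower $\mathbf n_{uv}$ by one. The old weight is at most $K_{uv}$ times the new one, and $x$ is still joined to $u$ in $F$. Switching the sources $xu$ bounds the contribution of $(u,v)$ by $K_{uv}Z_F^{xu}Z^{vz}$. □

From now on all couplings equal $\beta$. Regarding an increment $s$ as a second copy of each edge, Lemma 2.1 gives

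$$\tau_{\beta+s}\le\tau_\beta+s\,\tau_\beta\mathbf A\,\tau_{\beta+s},\tag{6}$$

where $\mathbf A$ is the adjacency matrix. Primes will denote derivatives in $\beta$. The definition of $U_4$ gives

$$\tau'(o,z)=\sum_{ab\in E}\operatorname{Cov}(\sigma_o\sigma_z,\sigma_a\sigma_b)=\sum_{ab\in E}\big[N(o,a;b,z)+N(o,b;a,z)\big].\tag{7}$$

In particular $\chi'\le d\chi^2$.

PROPOSITION 2.2. *Let $G$ be transitive with $\chi<\infty$. Put $D=\chi'/\chi$ and $A_t=\{x:\tau(o,x)>t\}$. Then*

$$D\ge\sum_{ab\in E}|\tau(o,a)-\tau(o,b)|=\int_0^1|\partial A_t|\,dt.\tag{8}$$

*Moreover, for every vertex $z$,*

$$\sum_x\tau(o,x)\tau(x,z)\le B\,\big(\beta\tau(o,z)\big)',\qquad\text{and hence}\qquad\chi\le B(1+\beta D).\tag{9}$$

PROOF. The two terms in the bracket of (7) are nonnegative, and their difference is $\tau(o,a)\tau(b,z)-\tau(o,b)\tau(a,z)$. So the bracket is at least the absolute value of this difference. Summing over $z$ inside the absolute value gives $\chi\,|\tau(o,a)-\tau(o,b)|$, which proves (8).

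Inequality (9) is that of Aizenman and Graham, and we include the short proof. For a set $S$ containing $x$, Lemma 2.1 started from $z$ gives

$$\tau(z,x)\le\mathbf 1[z\in S]\,\tau(z,x)+\beta\sum_{u\in S,\ v\sim u}\tau_{V\setminus S}(z,v)\tau(u,x).$$

Take $S=S(o)$, average under $\mathbb P^{ox,\varnothing}$, and multiply by $\tau(o,x)$. By (3), the first term becomes $\tau(o,z)\tau(z,x)^2$. For the second, compute $\tau(o,x)\tau(v,z)\,\mathbb P^{ox,vz}(u\in S(o),\,v\notin S(o))$ by conditioning on $S(o)$, and again by conditioning on $S(v)$. Using (3) in $V\setminus S(v)$ and then (5), we get

$$\begin{aligned}\tau(o,x)\,\mathbb E^{ox,\varnothing}\big[\mathbf 1[u\in S(o)]\,\tau_{V\setminus S(o)}(v,z)\big]&=\tau(v,z)\,\mathbb E^{\varnothing,vz}\big[\tau_{V\setminus S(v)}(o,u)\,\tau_{V\setminus S(v)}(u,x)\big]\\&\le\tau(u,x)\,N(o,u;v,z).\end{aligned}$$

Therefore

$$\tau(o,x)\tau(x,z)\le\tau(o,z)\tau(z,x)^2+\beta\sum_u\sum_{v\sim u}\tau(u,x)^2N(o,u;v,z).$$

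Sum over $x$ and use (7) to get the first part of (9). Summing over $z$ gives the second.

On an infinite graph, apply the inequalities for fixed vertices in finite subgraphs and pass to the limit before summing. Since $0\le N(o,a;b,z)\le\tau(o,a)\tau(b,z)$ and $\chi<\infty$, dominated convergence applies. It also shows that, below $\beta_c$, $\chi$ is the integral of the function $\chi'$ given by (7). □

We also need the standard finite-size criterion [12]. Put

$$\varphi_k=\beta\sum_{u\in\Lambda_k,\ v\notin\Lambda_k,\ u\sim v}\tau_{\Lambda_k}(o,u).$$

LEMMA 2.3. (i) *For every $r$, $\sum_{k\le r}\varphi_k\le\beta d\,\chi_{\Lambda_r}(o)$.*

(ii) *If $\varphi_k<1$, then $\chi\le|\Lambda_k|/(1-\varphi_k)$. Also, the sum of $\tau(o,z)$ over the $z$ at distance at least $j(k+1)$ from $o$ is at most $\varphi_k^j\chi$.*

(iii) *If $G$ is infinite and $\beta=\beta_c<\infty$, then $\chi_{\Lambda_r}(o)\ge r/(\beta_cd)$ for all $r$.*

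PROOF. Part (i) holds because only vertices $u$ at distance exactly $k$ contribute to $\varphi_k$.

For (ii), apply Lemma 2.1 with $F$ the edges inside the ball of radius $k$ about the starting vertex. In any finite subgraph, the largest row sum $\chi^*$ of $\tau$ then satisfies $\chi^*\le|\Lambda_k|+\varphi_k\chi^*$. Iterating the same inequality gives the bound on the tail.

Finally, $\varphi_k$ is continuous in $\beta$, so (ii) forces $\varphi_k\ge1$ at $\beta_c$. Now (iii) follows from (i). □

**3. Locality and the emergence of a giant.** The two inequalities of Proposition 2.2 complement each other. The first is strong when the bubble is large and the second when it is small. This is easiest to see on infinite graphs.

THEOREM 3.1. *There are absolute constants $\beta_+$ and $C$ with the following property. On every infinite transitive graph of superlinear growth, $\beta_c\le\beta_+$ and*

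$$\beta_c-\beta\le C\chi(\beta)^{-1/3}\qquad\text{for }\beta<\beta_c.$$

*If $G$ and $H$ are two such graphs of degree $d$ whose rooted balls of radius $r$ are isomorphic, then*

$$|\beta_c(G)-\beta_c(H)|\le C(d/r)^{1/3}.$$

PROOF. By (2), every finite set has $|\partial A|\ge c_0|A|^{1/2}$. So (8) and Minkowski's inequality give

$$D\ge c_0\int_0^1\|\mathbf 1_{A_t}\|_2\,dt\ge c_0\sqrt B\ge c_0.$$

By (9), $\chi\le C(1+\beta)D^3$. That is,

$$(\chi^{-1/3})'\le-c(1+\beta)^{-1/3}\qquad\text{on }(0,\beta_c).$$

Integrating from $0$, where $\chi=1$, gives $\beta_c\le\beta_+$. Integrating from $\beta$ gives the second assertion.

Suppose $\beta_c(G)<\beta_c(H)$. At $\beta=\beta_c(G)$, Lemma 2.3(iii) shows that the common ball has susceptibility at least $r/(\beta_+d)$, and hence so does $H$. Apply the second assertion to $H$. □

The finite version is a sprinkling principle. Once clusters are moderately large, a small increase in $\beta$ produces a giant.

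THEOREM 3.2. *For every $\beta_0$ there are $c,C>0$ such that the following holds for every finite transitive graph with $n\ge2$, all $\beta\le\beta_0$ and all $0<\varepsilon\le1$. If*

$$\chi(\beta)\ge C\varepsilon^{-3}\qquad\text{and}\qquad\operatorname{diam}G\le\frac{\varepsilon^3n}{C\log n},$$

*then $\chi(\beta+\varepsilon)\ge c\,\varepsilon n$.*

PROOF. Write $C_1$ and $c_1$ for the constants in the statement. They will be taken large and small respectively. All other constants depend only on $\beta_0$. Put $\kappa=C_1\varepsilon^{-3}\log n$. By (2),

$$|\partial A|\ge c_0\min\{|A|^{1/2},\kappa\}\qquad\text{for }|A|\le n/2.$$

Suppose that $\chi<c_1\varepsilon n$ throughout $[\beta,\beta+\varepsilon]$.

At any parameter in this interval, let $\mu$ be a median of $\tau(o,\cdot)$, so that $\mu\le2\chi/n$. Let $t_0=\inf\{t\ge\mu:|A_t|\le\kappa^2\}$. Splitting the integral in (8) at $t_0$ gives

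$$D\ge c_0\kappa(t_0-\mu)+c_0\big\|(\tau(o,\cdot)-t_0)_+\big\|_2.\tag{10}$$

Hence

$$B\le2\big\|(\tau(o,\cdot)-t_0)_+\big\|_2^2+2t_0\chi\le C\big(D^2+\chi D/\kappa+\chi^2/n\big).$$

Inserting this in (9) shows that $1+D\ge c\min\{\chi^{1/3},\kappa^{1/2},n/\chi\}$. The minimum is as large as we wish, by the choice of $C_1$ and $c_1$. So, with a smaller $c$,

$$D\ge c\min\{\chi^{1/3},\kappa^{1/2},n/\chi\}.\tag{11}$$

We now use the interval in three stages.

First, $\chi(\beta+\varepsilon/4)\ge\kappa^7$. Otherwise integrating (11) would give

$$\varepsilon/4\le C\big(\chi(\beta)^{-1/3}+\kappa^{-1/2}\log\kappa+c_1\varepsilon\big).$$

This is false when $C_1$ is large and $c_1$ is small, because $\kappa^{-1/2}\log\kappa\le C\kappa^{-1/3}$.

Second, consider $[\beta+\varepsilon/4,\beta+3\varepsilon/4]$. Since $\int D\le\log n$, the parameters with $D\ge\kappa$ have measure at most $\log n/\kappa\le\varepsilon/4$. At each of the others, (9) gives $B\ge c\kappa^6\ge2\kappa^5$.

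The sum $\sum_{y\sim x}\sum_z|\tau(x,z)-\tau(y,z)|$ does not depend on $x$. Averaging it over $x$ and using (8) shows that it is at most $2D$. So at these parameters $\|\tau(x,\cdot)-\tau(y,\cdot)\|_2^2\le2\kappa$ for adjacent $x$ and $y$. For $z$ within distance $\kappa^2$ of $o$ it follows that

$$\sum_x\tau(o,x)\tau(x,z)=B-\tfrac12\|\tau(o,\cdot)-\tau(z,\cdot)\|_2^2\ge B-\kappa^5\ge B/2.$$

By (9), $(\beta\tau(o,z))'\ge1/2$ on a set of parameters of measure at least $\varepsilon/4$. Thus from $\beta+3\varepsilon/4$ onwards we have $\tau(o,z)\ge c_2\varepsilon$ throughout this ball, where $c_2=1/(8(\beta_0+1))$.

Take $c_1\le c_2/4$. The ball is then not the whole graph, so it has more than $\kappa^2$ vertices. In the last quarter of the interval we therefore have $t_0\ge c_2\varepsilon$ and $\mu\le c_2\varepsilon/2$. Now (10) gives $D\ge c_0c_2\kappa\varepsilon/2$. So $\log\chi$ increases there by at least $c_0c_2\kappa\varepsilon^2/8$. This exceeds $\log n$, which is a contradiction. □

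COROLLARY 3.3. *Let $G_j$ be finite transitive graphs with $n_j\to\infty$ vertices and diameter $o(n_j/\log n_j)$, converging locally to $G$. Then $\beta_c(G)\le\beta_+$, and*

$$\sup_j\chi_{G_j}(\beta)<\infty\quad\text{if }\beta<\beta_c(G),\qquad\liminf_j\frac{\chi_{G_j}(\beta)}{n_j}\ge c\min\{\beta-\beta_c(G),1\}\quad\text{if }\beta>\beta_c(G),$$

*where $c>0$ is absolute.*

PROOF. By (2), every finite set in $G$ has $|\partial A|\ge c_0|A|^{1/2}$. This is all that was used to prove $\beta_c\le\beta_+$.

If $\beta<\beta_c(G)$, then some $\varphi_k$ is less than $1$ in $G$, by Lemma 2.3(i). The same holds in $G_j$ for large $j$, and Lemma 2.3(ii) applies. Lemma 2.3(iii) gives $\chi_{G_j}(\beta_c(G))\to\infty$, so Theorem 3.2 proves the last assertion. □

REMARKS.

- If $\chi\ge cn$, the random-cluster model has a component of size $cn/2$ with probability at least $c/2$. For bounded degrees, the sharp threshold theorem of [17] makes this probability tend to one after any fixed increase in $\beta$.
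- The diameter condition, which is the one proposed in [6], cannot be weakened to $O(n/\log n)$. Take $\mathbb Z_L\times\mathbb Z_m$ with $m=\lfloor a\log L\rfloor$. Whatever the other edges do, all edges between two consecutive layers are closed with probability at least $L^{-2\beta a}$. So $\chi=o(n)$ when $2\beta a<1$, although the local limit is $\mathbb Z^2$.
- If $\operatorname{diam}G\le n^{1-a}$, one can take $\varepsilon=n^{-a/4}$ in Theorem 3.2. The transition then has polynomially small width.
- The random-cluster model is dominated by Bernoulli percolation with the same $p$. So Theorem 3.1 contains a short proof, given (2), of the theorem of [11] that $p_c<1$.

**4. Nonamenable graphs.** The aim of this section is the following.

THEOREM 4.1. *On an infinite transitive graph with $c(G)>0$,*

$$\frac1{d(\beta_c-\beta)}\le\chi(\beta)\le\frac1{c(G)(\beta_c-\beta)}\qquad\text{for }\beta<\beta_c.$$

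*If $G$ is also unimodular, then $\tau_\beta$ is a bounded operator on $\ell^2(V)$ for some $\beta>\beta_c$. In particular $B(\beta_c)<\infty$.*

The bubble condition $B(\beta_c)<\infty$ is the classical criterion for mean-field exponents [1, 4, 29]. The theorem also gives an interval of temperatures in which the plus state is magnetized while correlations in the free state tend to zero.

We prove the main estimate for finite and infinite graphs together. Let $G$ be unimodular, with $c(G)$ bounded below. Let $\mathcal H$ be $\ell^2(V)$ if $G$ is infinite, and the space of functions of mean zero if $G$ is finite. Let $P$ be the kernel of lazy simple random walk. By Cheeger's inequality, its norm on $\mathcal H$ is at most some $\rho\in(0,1)$ depending only on $d$ and the bound on $c(G)$.

On a unimodular graph, $L\mapsto L(o,o)$ is a trace on invariant operators. Hence a positive semidefinite kernel $L$ with row sum $\ell$ satisfies

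$$(P^iL)(o,o)\le\rho^iL(o,o)+\ell/n.\tag{12}$$

Call a kernel *$(a,m)$-dominated* if it is bounded above by a kernel with norm at most $a$ on $\mathcal H$ and row sum at most $m$. Both parameters add under sums and multiply under products. A kernel with row sum $m$ is $(m,m)$-dominated. If $\tau$ is $(a,m)$-dominated, then

$$B\le a^2+m^2/n.\tag{13}$$

The interaction between two currents that start $R$ random walk steps apart is measured by

$$I_R=\tfrac12\sum_{a,b,z}P^R(a,b)\,|U_4(o,a,b,z)|.$$

The first part of (4), applied to two pairings, gives

$$\tfrac12|U_4|\le\big[\tau(o,a)\tau(o,b)\big]^{1/2}\big[\tau(z,a)\tau(z,b)\big]^{1/2}.$$

The last factor sums over $z$ to at most $\chi$. So, with $g=\tau(o,\cdot)^{1/2}$,

$$I_R\le\chi\langle g,P^Rg\rangle\le\chi\big(\rho^R\chi+\|g\|_1^2/n\big),\tag{14}$$

where the last term is absent if $G$ is infinite. The second part of (4), together with (12) for $L=\tau\tau$, gives

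$$I_R\le\chi^2\big(\rho^RB+\chi^2/n\big).\tag{15}$$

PROPOSITION 4.2. *Given $d$, $\rho$ and $\beta_0$, there is $C_0$ with the following property. Suppose that $\beta\le\beta_0$ and $\chi<\infty$, and that an integer $R\ge1$ and a number $0<\delta\le1$ satisfy*

$$\chi/n\le\rho^R,\qquad I_R\le\delta\chi^2,\qquad\delta\chi\ge C_0^R.$$

*Then $\tau$ is $\big(C_0(\delta+R^2\rho^R)\chi,\ C_0\chi\big)$-dominated.*

The idea is that most of the mass of $\tau$ is carried by paths containing a stretch of random walk, and such a stretch contracts $\mathcal H$. We use the backbone expansion [1], which we now recall.

Put $\theta=\tanh\beta$. On a finite graph let $\mathcal Z_F^A$ be the sum of $\theta^{|H|}$ over the $H\subseteq F$ whose set of vertices of odd degree is $A$. Then $\tau_F(x,z)=\mathcal Z_F^{xz}/\mathcal Z_F^\varnothing$.

Order the edges at each vertex. Given $H$ with odd vertices $xz$, walk from $x$ as follows. At each vertex, inspect the previously uninspected edges in order until one in $H$ is found, and cross it. Stop on first reaching $z$. By parity the walk cannot get stuck earlier.

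Call a trail $\eta$ that can be produced in this way a *backbone*. Let $\eta^+$ be its final vertex, which it visits only once. Let $V(\eta)$ be its vertex set and $\bar\eta$ the set of edges it inspects. Its weight is

$$\omega(\eta)=\theta^{|\eta|}\mathcal Z^\varnothing_{E\setminus\bar\eta}\big/\mathcal Z_E^\varnothing.$$

Write $\eta\preceq\gamma$ if $\eta$ is an initial segment of $\gamma$. Backbones start at $o$ unless we say otherwise.

LEMMA 4.3. *For any backbone $\eta$ and vertices $a,b,z$,*

$$\omega(\eta)\,\tau_{V\setminus(V(\eta)\setminus\{\eta^+\})}(\eta^+,z)\ \le\sum_{\gamma\succeq\eta,\ \gamma^+=z}\omega(\gamma)\ \le\ \omega(\eta)\,\tau(\eta^+,z),\tag{16}$$

$$\omega(\gamma)\ge(\theta2^{-d})^{|\gamma|-|\eta|}\,\omega(\eta)\qquad\text{if }\gamma\succeq\eta,\tag{17}$$

$$\sum_{\gamma^+=a}\omega(\gamma)\big[\tau(b,z)-\tau_{V\setminus V(\gamma)}(b,z)\big]\le\tfrac12|U_4(o,a,b,z)|.\tag{18}$$

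*In particular, the backbones ending at $z$ have total weight $\tau(o,z)$.*

PROOF. Suppose $\eta$ does not visit $z$ before its end. The walk begins with $\eta$ exactly when $H\cap\bar\eta$ is the edge set of $\eta$. So the sum in (16) equals $\omega(\eta)\tau_{E\setminus\bar\eta}(\eta^+,z)$. Every edge of $\bar\eta$ meets $V(\eta)\setminus\{\eta^+\}$, and (16) follows. If $\eta$ visits $z$ earlier, both the sum and the lower bound vanish.

Each step inspects at most $d$ edges. Adding an edge $uv$ to $F$ multiplies $\mathcal Z_F^\varnothing$ by $1+\theta\tau_F(u,v)\le2$. This gives (17).

The odd edges of a current with sources $oa$ form a set $H$ with probability proportional to $\theta^{|H|}$. Under $\mathbb P^{oa,\varnothing}$ the backbone of $H$ lies in $S(o)$, so (18) follows from (5).

On an infinite graph the weights converge along an exhaustion, being finite products of $\theta$'s and factors $(1+\theta\tau_F(u,v))^{-1}$. By (16), the backbones to $z$ that reach distance $r$ have total weight at most the sum of $\tau(o,\cdot)$ over the sphere of radius $r$. This tends to zero when $\chi<\infty$, so the statements pass to the limit. □

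PROOF OF PROPOSITION 4.2. Taking $C_0$ large, we may assume $\chi\ge4/(1-\rho)$. Lemma 2.1 with $F=\varnothing$ gives $\chi\le1+\beta d\chi$, so $\beta\ge1/(2d)$ and $\theta$ is bounded below. Put $t=1/(\delta\chi)\le C_0^{-R}$, and

$$q_r=(R+2-r)\rho^{R+1-r},\qquad Q=\sum_{r=2}^{R+1}q_rP^r.$$

The kernel $Q$ has row sum at most $(1-\rho)^{-2}$, and norm at most $R^2\rho^R$ on $\mathcal H$.

*Marking corridors.* Let $y=(y_0,\dots,y_r)$ be a path of the lazy walk with $2\le r\le R+1$, and let $P(y)$ be the product of its transition probabilities. Say that $y$ is *free for* the backbone $\eta$ if

$$y_0=\eta^+,\qquad y_1,\dots,y_r\notin V(\eta),\qquad y_r\notin\{y_1,\dots,y_{r-1}\}.$$

In that case, appending the loop-erasure of $y$ to $\eta$ produces a backbone $\eta y$, since every new step goes to an unvisited vertex. Call the appended part a *corridor*. Mark each such pair $(\eta,y)$ independently with probability

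$$m(\eta,y)=t\,q_rP(y)\,\omega(\eta)/\omega(\eta y).$$

Fix a backbone $\gamma$ and one of its steps. Consider the pairs with $\eta y\preceq\gamma$ whose corridor contains that step. By (17), their marking probabilities sum to at most

$$t(R+1)(1-\rho)^{-2}(2^d/\theta)^{R+1}\le1,\tag{19}$$

if $C_0$ is large. In particular every $m(\eta,y)$ is at most $1$.

Let $W(\gamma)$ be the probability that no pair with $\eta y\preceq\gamma$ is marked, and put $\nu=\omega W$. Let $Z(x,z)$ be the total $\nu$-weight of the backbones from $x$ to $z$, averaged over independent uniform orderings at the vertices. Then $Z$ is a kernel. Let $\zeta$ be its row sum. The estimates below are proved for each ordering and then averaged.

*An upper bound on $\tau$.* If some pair along $\gamma$ is marked, take one with $\eta y$ shortest. No pair along $\eta$ is then marked. Hence

$$1-W(\gamma)\le\sum_{\eta y\preceq\gamma}W(\eta)\,m(\eta,y).\tag{20}$$

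Multiply by $\omega(\gamma)$, sum over the $\gamma$ ending at $z$, and use the upper bound in (16). The result is

$$\tau\le Z+t\,ZQ\tau.\tag{21}$$

*An upper bound on $\zeta$.* We claim that the right side of (20) is at most $2$. It is the expected number of marked pairs $(\eta,y)$ along $\gamma$ such that nothing along $\eta$ is marked. Order the pairs by the length of $\eta y$, breaking ties arbitrarily, and condition on the first marked pair. The corridor of any other pair that is counted must contain the last step of this first corridor. The later marks are independent of the conditioning, so (19) proves the claim.

Multiply this bound by $\omega(\gamma)$, sum over all $\gamma$, and use the lower bound in (16). We obtain

$$t\sum_rq_r\Sigma_r\le2\chi,\tag{22}$$

where

$$\Sigma_r=\sum_\eta\nu(\eta)\sum_{\substack{y\text{ free for }\eta\\\text{of length }r}}P(y)\,\chi_{V\setminus(V(\eta)\cup\{y_1,\dots,y_{r-1}\})}(y_r).$$

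It remains to bound the left side of (22) from below. For each $\eta$, let $X_0,\dots,X_R$ be a lazy walk from $\eta^+$, and write $V'=V\setminus V(\eta)$. By (18) and $W\le1$,

$$\zeta\chi-I_R\le\sum_\eta\nu(\eta)\,\mathbb E\,\chi_{V'}(X_R).\tag{23}$$

Only walks with $X_R\in V'$ contribute. Let $i$ be the last time at which such a walk is in $V(\eta)$, and let $Y=\{X_{i+1},\dots,X_R\}$. Apply Lemma 2.1 in $V'$, with $F$ the edges inside $V'\setminus Y$, starting from each $z\in V'\setminus Y$. Adding the terms with $z\in Y$ gives

$$\chi_{V'}(X_R)\le\sum_{j=i+1}^R\tau(X_j,X_R)\Big(1+\beta\sum_{v\sim X_j}\chi_{V'\setminus Y}(v)\Big).$$

Let $\eta'$ be the part of $\eta$ up to its first visit to $X_i$. This is a backbone, and $W(\eta)\le W(\eta')$. For each $v\in V'\setminus Y$ adjacent to $X_j$, the path $y=(X_i,\dots,X_j,v)$ is free for $\eta'$. It has length $j-i+1$, and its last step has probability $1/(2d)$. Also, $\chi_{V'\setminus Y}(v)$ is at most the susceptibility attached to $(\eta',y)$ in $\Sigma_{j-i+1}$.

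Fix $i$, $j$, $\eta'$ and $y$, and sum over everything else. By (16), the backbones $\eta\succeq\eta'$ ending at $X_0$ have $\nu$-weight at most $\nu(\eta')\tau(X_i,X_0)$. So the sum over $\eta$ and the first $i$ steps of the walk contributes at most $\nu(\eta')k_i$, where $k_i=(P^i\tau)(o,o)$. The last $R-j$ steps contribute $k_{R-j}$. By (12), $k_i\le2\rho^i$ for $i\le R$. Thus (23) gives

$$\zeta\chi-I_R\le\frac{2\zeta}{1-\rho}+2d\beta\sum_{0\le i<j\le R}k_ik_{R-j}\Sigma_{j-i+1}\le\frac{\zeta\chi}2+8d\beta\sum_rq_r\Sigma_r.$$

Together with (22), this yields

$$\zeta\le2I_R/\chi+32d\beta/t\le C\delta\chi.$$

In particular $t\zeta\le C$. The right side of (21) therefore has row sum at most $C\chi$, and norm at most $C(\delta+R^2\rho^R)\chi$ on $\mathcal H$. □

PROOF OF THEOREM 4.1. By (8), $D\ge c(G)\int|A_t|\,dt=c(G)\chi$. So $(1/\chi)'\le-c(G)$, which gives $\beta_c<\infty$ and the upper bound. We have $\chi(\beta_c)=\infty$ by Lemma 2.3(iii), and $(1/\chi)'\ge-d$. Since $\chi$ is an increasing limit of continuous increasing functions, it is left-continuous, and the lower bound follows.

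Now let $G$ be unimodular, and fix $R$. By (14), Proposition 4.2 applies with $\delta=\rho^R$ once $\beta$ is close enough to $\beta_c$. It gives $\|\tau_\beta\|\le2C_0R^2\rho^R\chi$. As $R$ is arbitrary,

$$(\beta_c-\beta)\|\tau_\beta\|\to0\qquad\text{as }\beta\uparrow\beta_c.$$

Choose $\beta$ so that $s=2(\beta_c-\beta)$ satisfies $sd\|\tau_\beta\|\le1/2$. By (6), the two-point function at $\beta+s$ has norm at most $2\|\tau_\beta\|$ on every finite subgraph. The same then holds on $G$. □

**5. Expanders.** On the complete graph with couplings $\beta/n$, the derivative $\chi'$ has order $\chi^2$ until $\chi$ reaches $\sqrt n$, and order $n$ just afterwards. The susceptibility of every transitive expander grows at least this fast.

THEOREM 5.1. *Given $b>0$ and $d$, there is $c>0$ such that on every transitive $b$-expander of degree $d$,*

$$c\min\{\chi^2,n\}\le\chi'\le d\chi^2\qquad\text{whenever }\chi\le n/4.$$

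*Consequently, if $n\ge16$ and $\beta_*$ is defined by $\chi(\beta_*)=\sqrt n$, then*

$$\chi(\beta)\asymp\frac1{\beta_*-\beta+n^{-1/2}}\quad\text{for }\beta\le\beta_*,\qquad\chi(\beta)\ge\min\{n/4,\ \sqrt n+c(\beta-\beta_*)n\}\quad\text{for }\beta\ge\beta_*.$$

Thus $\langle M^2\rangle^{1/2}$ has order $n^{3/4}$ on an interval of length of order $n^{-1/2}$ about $\beta_*$. It is $o(n^{3/4})$ when $(\beta-\beta_*)\sqrt n\to-\infty$, and of larger order when $(\beta-\beta_*)\sqrt n\to\infty$.

In this section constants depend only on $b$ and $d$. We start with a crude estimate.

LEMMA 5.2. *If $\chi\le n/4$, then $\beta\le C$, $D\ge b/2$ and $\chi'\ge c\min\{\chi^{3/2},n\}$.*

PROOF. Let $\mu\le2\chi/n\le1/2$ be a median of $\tau(o,\cdot)$, and let $f=(\tau(o,\cdot)-\mu)_+$. By (8),

$$D\ge b\|f\|_1\ge b/2.\tag{24}$$

As $f\le1$, we get $B\le2\|f\|_2^2+2\mu\chi\le2D/b+4\chi^2/n$. So (9) gives

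$$(1+\beta)D\ge c\min\{\chi^{1/2},n/\chi\}.$$

Integrating, $\log(1+\beta)\le C\int_1^{n/4}(x^{-3/2}+1/n)\,dx\le C$, and the lemma follows. □

The main point is to bound the bubble. We do so by two applications of Proposition 4.2. The first is at a bounded scale and uses (14). The second is at a polynomial scale and uses (15).

LEMMA 5.3. *If $\chi\le n^{2/3}$, then $\tau$ is $(C,C\chi^{1.01})$-dominated.*

PROOF. We choose constants $R$, then $\chi_0$, then $n_0$, each large in terms of the previous ones. The claim is trivial if $\chi\le\chi_0$ or $n\le n_0$. Otherwise define $\beta_0<\beta$ by $\chi(\beta_0)=\chi_0$.

When $\chi\le\chi_0^2$, Lemma 2.3(i) gives $\varphi_k\le1/2$ for some $k\le C\chi_0^2$. By Lemma 2.3(ii), for each $\epsilon>0$ all but $\epsilon\chi$ of the mass of $\tau(o,\cdot)$ then lies in a ball whose size is bounded in terms of $\epsilon$ and $\chi_0$. For large $n$ this has two consequences.

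The first is that $\|f\|_1\ge\chi/2$ in (24), so that $\chi'\ge b\chi^2/2$ while $\chi\le\chi_0^2$. Using Lemma 5.2 beyond that point, we get

$$s:=\beta-\beta_0\le C_1/\chi_0,$$

where $C_1$ does not depend on $R$ or $\chi_0$.

The second is that $\|g\|_1^2/n\le\rho^R\chi_0$ at $\beta_0$, by Cauchy–Schwarz inside and outside the ball. So by (14), Proposition 4.2 applies at $\beta_0$ with $\delta=2\rho^R$.

The kernel $K=s\tau_{\beta_0}\mathbf A$ is therefore $(a,r)$-dominated, with $a=CR^2\rho^R$ and a constant $r\ge2$. Neither $C$ nor $r$ depends on $R$ or $\chi_0$. Choose $R$ so that $a\le r^{-100}$. Iterating (6),

$$\tau_\beta\le\sum_{k<m}K^k\tau_{\beta_0}+K^m\tau_\beta.\tag{25}$$

Take $m=\lceil\log\chi/\log(1/a)\rceil$, so that $a^m\chi\le1$ and $r^m\le r\chi^{0.01}$. The right side of (25) is $(2\chi_0+1,\ 2r^m\chi)$-dominated, as required. □

LEMMA 5.4. *If $\chi\le n^{2/3}$, then $\tau$ is $(C,C\chi)$-dominated, and so $B\le C(1+\chi^2/n)$.*

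PROOF. We may assume $\chi=\chi(\beta)$ is large. Lemma 5.3 and (13) give $B\le C(1+\chi^{2.02}/n)$ at $\beta$ and at all smaller parameters. By (9) and Lemma 5.2, it follows that $\chi'\ge c\min\{\chi^2,n\chi^{-0.02}\}$ at those parameters.

Define $\beta_1$ by $\chi(\beta_1)=\chi_1:=\chi^{1/4}$. Since $n\ge\chi^{3/2}$,

$$s:=\beta-\beta_1\le C\big(1/\chi_1+\chi^{1.02}/n\big)\le C/\chi_1,\qquad\text{and}\qquad B(\beta_1)\le C.$$

Take $R=\lfloor c'\log\chi_1\rfloor$, with $c'$ small enough that $C_0^R\le\chi_1^{1/2}$ and $\rho^R\ge1/\chi_1$. By (15), there is a constant $\alpha\in(0,1/2)$ such that, at $\beta_1$,

$$I_R\le\chi_1^{2-\alpha}\qquad\text{and}\qquad R^2\rho^R\le\chi_1^{-\alpha}.$$

Proposition 4.2 with $\delta=\chi_1^{-\alpha}$ shows that $K=s\tau_{\beta_1}\mathbf A$ is $(C\chi_1^{-\alpha},C)$-dominated.

Now use (25) with $\beta_1$ in place of $\beta_0$, and with the fixed number of terms $m=\lceil4/\alpha\rceil$. Since $\chi_1^{-\alpha m}\chi\le1$, the last term is $(C,C\chi)$-dominated. So are the others, because Lemma 5.3 applies to $\tau_{\beta_1}$ and $\chi_1^{1.01}\le\chi$. The bound on $B$ follows from (13). □

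PROOF OF THEOREM 5.1. The upper bound on $\chi'$ was noted after (7). If $\chi\ge n^{2/3}$, the lower bound is Lemma 5.2. Otherwise (9) and Lemma 5.4 give $1+\beta D\ge c\min\{\chi,n/\chi\}$. Since $\beta\le C$ and $D\ge b/2$, this is the required inequality. The remaining statements follow by integration. □

REMARKS.

- By (4), the fourth cumulant of $M/\sqrt{n\chi}$ is at most $2\chi^2/n$ in absolute value. By Newman's theorem [27], the magnetization is therefore asymptotically Gaussian whenever $(\beta_*-\beta)\sqrt n\to\infty$.
- If the expanders converge locally to $G$, then $\beta_*\to\beta_c(G)$, by Corollary 3.3.

**6. Concluding remarks.** Above the window, Theorem 5.1 gives only the lower bound $\chi\ge c(\beta-\beta_*)n$. We expect the method of Aizenman and Fernández [4], together with Lemma 5.4, to give a matching upper bound, but we have not carried this out. We also expect that $M/n^{3/4}$ converges, after scaling by a constant, to the quartic law of the Curie–Weiss model.

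Corollary 3.3 says nothing about the critical point itself. The Ising version of Conjecture 1.1 in [6], that the giant is unique uniformly in $\beta$, is not proved here. Nor have we removed unimodularity from the second part of Theorem 4.1.

Finally, (1) is a feature of the Ising model. The planar critical exponents indicate that its literal analogue fails for independent percolation: at correlation length $\xi$, the two sides would have orders $\xi^{3/4}$ and $\xi^{19/24}$. It would be interesting to know for which $q$ the random-cluster model satisfies an inequality of this kind.
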